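# The Rasmussen invariant is PSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the computational complexity of the Rasmussen invariant. Over every field, deciding whether it vanishes is PSPACE-complete, even for knot diagrams with a bounded number of local maxima. We also obtain an unconditional lower bound for the memory needed to compute it.

## 1. Introduction

The Rasmussen invariant $s_{\mathbb F}(K)$ of a knot $K$ over a field $\mathbb F$ [Ras, MTV] owes much of its success to being computable. Machine calculations of it enter Piccirillo's proof that the Conway knot is not slice [Pic], as well as attacks on the smooth four-dimensional Poincaré conjecture [FGMW]. The algorithms in use scan a diagram from one end to the other, and are designed for narrow diagrams [BN2, Sch].

How efficient such algorithms can be has remained unclear. Khovanov homology is hard to compute because it determines the Jones polynomial [JVW, S+]. This argument says nothing about the single integer $s_{\mathbb F}$. It also says nothing about narrow diagrams, whose Jones polynomials can be found in polynomial time [Mak]. Kelomäki and Schütz [KS] gave polynomial-time algorithms for the Khovanov homology of closed 3-braids, and for the extremal homological degrees of closed braids on any fixed number of strands. In the other direction, de Mesmay, Rieck, Sedgwick and Tancer [MRST] proved that several four-dimensional invariants of links with many components are NP-hard. We know of no published lower bound for the complexity of $s_{\mathbb F}$.

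In this paper, we determine that complexity.

**Theorem 1.1.** *There is a constant $k$ with the following property. For every field $\mathbb F$, deciding from a knot diagram whether $s_{\mathbb F}=0$ is PSPACE-complete, and it remains so for diagrams with at most $k$ local maxima.*

Thus, unless P = PSPACE, no algorithm computes $s_{\mathbb F}$ in polynomial time on all diagrams of bounded girth or treewidth. Unless NP = PSPACE, the value of $s_{\mathbb F}$ cannot even be certified in polynomial time. This sets it apart from the Seifert genus, which can [AHT, Lac].

The difficulty is already present in a single crossing change.

**Theorem 1.2.** *Let $L$ be a language in PSPACE. There are a constant $k$ and a polynomial-time algorithm that turns a word $x$ into an integer $m$ and diagrams of knots $K_+$ and $K_-$, as follows. The diagrams have at most $k$ local maxima, they differ in one crossing, and for every field $\mathbb F$,*

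$$s_{\mathbb F}(K_-)=m,\qquad s_{\mathbb F}(K_+)=\begin{cases}m+2&\text{if }x\in L,\\ m&\text{if }x\notin L.\end{cases}$$

Lewark, Marino and Zibrowius [LMZ], refining work of Alishahi [Ali] and Alishahi–Dowlin [AD], attach to a tangle replacement a pair of chain maps in opposite directions, and keep track of both gradings. For a crossing change, they obtain maps

$$\operatorname{CBN}(K_+)\longrightarrow \operatorname{CBN}(K_-)\quad\text{and}\quad \operatorname{CBN}(K_-)\longrightarrow \operatorname{CBN}(K_+)\tag{1}$$

between Bar-Natan complexes over $\mathbb Z[G]$. These preserve the homological grading, have quantum degrees $-2$ and $0$, and compose to $G$ up to homotopy. This leads to their lower bound $\lambda^0$ for the Gordian distance.

We construct graded pairs of maps for replacements that remove clasps and triple crossings. Applied to all crossings of a diagram at once, they identify the cycles of top quantum degree that survive setting $G=1$. As a result, $s_{\mathbb F}$ depends on the existence of certain paths, and of a homotopy between them, in a cell complex of exponential size. We then make these paths trace the run of a Turing machine.

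The construction has three further consequences.

**Corollary 1.3.** *Let $\mathbb F$ be a field, and let $c$ denote the number of crossings of the input diagram.*

1. *For every $\varepsilon>0$, approximating $s_{\mathbb F}$ with additive error $c^{1-\varepsilon}$ is PSPACE-hard, even for diagrams of bounded girth.*
2. *No algorithm computes $s_{\mathbb F}$ with $o(c)$ bits of work space. This requires no complexity-theoretic hypothesis.*
3. *Computing the bound $\lambda^0(K;\mathbb F)$ of [LMZ] for the unknotting number is PSPACE-hard.*

Two other sources should be named. The description of an extreme quantum degree by a cell complex follows the example of González-Meneses, Manchón and Silvero [GMS]. Our combinatorial input is a version of token sliding, whose PSPACE-completeness on planar and on narrow graphs is due to Hearn–Demaine [HD], Wrochna [Wro] and van der Zanden [Zan]. We prove the version that we need.

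**Structure of the paper.** Section 2 recalls the Bar-Natan complex and constructs the replacement maps. Section 3 relates $s_{\mathbb F}$ to paths in cell complexes. Section 4 encodes Turing machines in plane graphs. Theorem 1.2 is proved in Section 5, and Theorem 1.1 and Corollary 1.3 in Section 6. Appendix A contains a computation of tangle complexes.

## 2. A review of the Bar-Natan complex

### 2.1. Homology over $\mathbb Z[G]$

We use the Frobenius algebra $\mathbb Z[G][X]/(X^2-GX)$ with comultiplication

$$\Delta(1)=1\otimes X+X\otimes1-G\,(1\otimes1),\qquad \Delta(X)=X\otimes X.$$

This is the convention of [LMZ], up to the sign of $G$. The labels $1$ and $X$ have quantum degrees $1$ and $-1$, and $G$ has degree $-2$. Homological and quantum shifts are denoted by $t$ and $q$. The reduced complex $\operatorname{CBN}(K)$ is spanned by the generators that label the circle through a basepoint by $X$. It is shifted so that the unknot has complex $t^0q^0\mathbb Z[G]$.

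Over a field, $\operatorname{CBN}(K)$ is homotopy equivalent to the sum of $t^0q^{s_{\mathbb F}(K)}\mathbb F[G]$ and of shifted complexes $\mathbb F[G]\xrightarrow{G^a}\mathbb F[G]$; see [LMZ, Section 2.1]. Hence the homology at $G=1$ is one-dimensional and lies in homological degree $0$. Moreover,

> $s_{\mathbb F}(K)$ is the largest quantum degree of a homogeneous cycle whose homology class at $G=1$ is non-zero.

The invariant $s_{\mathbb F}$ is even, is additive under connected sum, and changes sign under mirroring.

### 2.2. The chain complexes of clasps and switches

For a tangle $T$, let $[T]$ be its complex in Bar-Natan's category of dotted cobordisms, with the local relations of our Frobenius algebra. We identify cobordisms that are homeomorphic relative to the boundary. Such complexes, and maps and homotopies between them, can be glued along planar diagrams [BN1].

A *clasp* is the 2-braid $\sigma_1^2$. A *switch* is the 3-braid $\sigma_1\sigma_2\sigma_1$, and a *mirror switch* is its mirror image. We regard these as tangles in a disc, which may be rotated. We orient them so that their ends point alternately in and out. Switches and mirror switches are the triple crossings of Adams [Ada].

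Write $e_i$ for the Temperley–Lieb diagrams. On two strands, put $E=e_1$. On three strands, put

$$I=1,\qquad Y=e_1,\qquad O=e_2,\qquad \{P_1,P_2\}=\{e_1e_2,\,e_2e_1\},$$

where the last two may be numbered in either order.

The six ends divide the boundary of the disc into six arcs. Shade every other arc, starting with the left side of the braid. Call this first arc the *pivot*, and the other two shaded arcs the *targets*. When the shading is extended into the disc,

- $O$ keeps the three shaded arcs apart, and $Y$ joins them all;
- $I$ joins the two targets;
- each of $P_1,P_2$ joins the pivot to one target, and is said to *point at* that target.

Let $\mathbb B$ be the bigon with vertices $P_1,P_2$, edges $O,Y$ and face $I$. Orient it so that $\partial I=O-Y$ and $\partial O=\partial Y=P_2-P_1$. The next lemma is standard, and is proved in Appendix A.

**Lemma 2.1.** *Up to homotopy equivalence, the complexes of these tangles are*

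$$\begin{aligned}
\text{clasp:}\quad& t^{-2}q^{-4}\,1\xrightarrow{\ \text{saddle}\ } t^{-1}q^{-3}E\xrightarrow{\ X_1-X_2\ } q^{-1}E,\\
\text{switch:}\quad& t^{-2}q^{-3}I\longrightarrow t^{-1}q^{-2}(O\oplus Y)\longrightarrow q^{-1}(P_1\oplus P_2),\\
\text{mirror switch:}\quad& q\,(P_1\oplus P_2)\longrightarrow tq^{2}(O\oplus Y)\longrightarrow t^2q^{3}I.
\end{aligned}$$

*Here $X_1,X_2$ are dots on the two arcs of $E$. In the second complex, all components are saddles, with the signs of the cellular boundary of $\mathbb B$. The third complex is dual to the second.*

From now on, $[T]$ denotes these models. Put $T_0=E$ if $T$ is a clasp, and $T_0=P_1$ in the other two cases.

**Lemma 2.2.** *For each of the three tangles $T$, there are homogeneous chain maps*

$$f\colon T_0\to[T],\qquad g\colon [T]\to T_0$$

*that preserve the homological grading and have the following properties. The composite $g\circ f$ is a composite of saddles. So is the restriction of $g$ to each summand of homological degree $0$, except that $g$ vanishes on the summand $P_2$ of the mirror switch.*

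Here the identity counts as a composite of saddles.

*Proof.* For the clasp, let $f$ be the inclusion of the last term. Let $g$ be the composite of two saddles $E\to1\to E$ on that term. This cobordism is connected, so it annihilates $X_1-X_2$.

Let $\theta_1\colon P_1\to P_1$ and $\theta_2\colon P_2\to P_1$ be the connected cobordisms of Euler characteristic $-1$. The first is the identity with two tubes attached, and the second is a disc with one tube attached. Each is a composite of four saddles.

For the switch, let $f$ be the inclusion of $P_1$, and let $g=(\theta_1,\theta_2)$. The composites $O\to P_\nu\xrightarrow{\theta_\nu}P_1$, for $\nu=1,2$, are connected and have the same boundary and Euler characteristic. They therefore agree. The same holds with $Y$ in place of $O$, so $g$ is a chain map.

For the mirror switch, take the dual maps. Then $g$ is the projection to $P_1$. ∎

## 3. Switch diagrams

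We now study diagrams assembled from these three tangles. We describe their top quantum degree, and then use Lemma 2.2 to decide when it equals $s_{\mathbb F}$.

### 3.1. Definitions and basic properties

A *switch diagram* $D$ is a link diagram whose crossings lie in disjoint discs, each containing a clasp, a switch or a mirror switch. We allow at most one mirror switch, and the word "switch" on its own never refers to it. Colour the regions outside the discs as a checkerboard, and orient the arcs as the boundary of the shaded regions. This gives every disc the orientation required in Section 2.2.

Choose a basepoint outside the discs. Gluing the models of Lemma 2.1 gives a complex $C(D)\simeq\operatorname{CBN}(D)$. A *resolution* is a choice of one summand in each disc. Its *top generator* labels the based circle by $X$ and all other circles by $1$. Its *level* is the quantum degree of this generator:

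$$\text{level}=(\text{sum of the quantum shifts})+(\text{number of circles})-1.$$

Let $j=j(D)$ be the largest level.

**Lemma 3.1.** *In quantum degree $j$, the complex $C(D)$ has as a basis the top generators of the resolutions of level $j$. These resolutions use the last term of every clasp. Each saddle in the differential that leaves such a resolution sends its top generator to another top generator of level $j$.*

*Proof.* All other generators, and all multiples of $G$, have degree less than $j$. Moving a clasp from an earlier term to its last term raises the level by at least $2$. A saddle in the differential raises the shift by $1$, so it preserves the level if it is a merge and raises it by $2$ if it is a split. At level $j$, only merges are possible. ∎

Suppose that $D$ has $N$ switches and a mirror switch. A choice of summands at the switches is a cell of $\mathbb B^N$. We call the vertices of $\mathbb B^N$ *states*, and a change of a state at one switch a *flip*.

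For $\rho\in\{P_1,P_2,O,Y,I\}$, resolve the mirror switch as $\rho$ and each clasp by its last term. Let $\mathcal X_\rho\subset\mathbb B^N$ consist of the cells that then have level $j$. By Lemma 3.1, these sets are subcomplexes, and

$$\mathcal X_{P_1}\cup\mathcal X_{P_2}\subset\mathcal X_O\cap\mathcal X_Y,\qquad \mathcal X_O\cup\mathcal X_Y\subset\mathcal X_I.$$

Moreover, the part of $C(D)$ of quantum degree $j$ is the total complex of the following sequence of cellular chain complexes:

$$C_*(\mathcal X_{P_1})\oplus C_*(\mathcal X_{P_2})\longrightarrow C_*(\mathcal X_O)\oplus C_*(\mathcal X_Y)\longrightarrow C_*(\mathcal X_I).\tag{2}$$

The maps are $(z_1,z_2)\mapsto(z_2-z_1,\,z_2-z_1)$ and $(y,y')\mapsto y-y'$. A $d$-cell in position $p\in\{0,1,2\}$ has homological degree $p-d$.

**Lemma 3.2.** *Suppose that two vertices of $\mathcal X_\rho$ differ by a flip. Then $\mathcal X_\rho$ contains at least one of the two edges between them. If it contains both, then it contains the bigon that they bound.*

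*Proof.* Outside the switch in question, the resolution connects the six ends by the reflection of some $M\in\{I,O,Y,P_1,P_2\}$. Filling in $M'$ creates three circles if $M'=M$, two if $M'$ and $M$ differ by a saddle, and one otherwise. Since $P_1$ and $P_2$ give the same number, $M$ is $O$, $Y$ or $I$. In the first two cases, the edge $M$ has level $j$ and the other edge does not. In the third case, all five cells have level $j$. ∎

Consequently, a sequence of flips through vertices of $\mathcal X_\rho$ determines a path in $\mathcal X_\rho$, uniquely up to homotopy relative to its endpoints.

### 3.2. Relationship with the $s$-invariant

**Proposition 3.3.** *Let $D$ be a switch diagram of a knot $K$, and let $\mathbb F$ be a field. Then $s_{\mathbb F}(K)\le j(D)$, with equality if $D$ has no mirror switch. If $D$ has a mirror switch, the following hold.*

1. *If $s_{\mathbb F}(K)=j(D)$, then some component of $\mathcal X_Y$ meets both $\mathcal X_{P_1}$ and $\mathcal X_{P_2}$.*
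2. *Suppose that a vertex of $\mathcal X_{P_1}$ is joined to a vertex of $\mathcal X_{P_2}$ by a path in $\mathcal X_O$ and by a path in $\mathcal X_Y$. If these paths are homotopic in $\mathcal X_I$ relative to their endpoints, then $s_{\mathbb F}(K)=j(D)$.*

*Proof.* We work over $\mathbb F$. The inequality holds because $C(D)$ vanishes above quantum degree $j$.

Replace every tangle $T$ in $D$ by $T_0$, and call the resulting crossingless diagram $D_0$. The maps of Lemma 2.2 glue to chain maps

$$f\colon C(D_0)\to C(D),\qquad g\colon C(D)\to C(D_0).$$

No signs arise, as all the maps are supported in homological degree $0$.

On the module of any crossingless diagram, let $\operatorname{ev}$ be the map to $\mathbb F$ that sets $G$ and every $X$ equal to $1$. It is multiplicative, and it sends both $\Delta(1)$ and $\Delta(X)$ to $1$. Hence it is unchanged by composition with a saddle.

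Put $\varphi=\operatorname{ev}\circ g$. This map vanishes on boundaries, and $\varphi\circ f=\operatorname{ev}\neq0$. The image of $f$ consists of cycles, so $\varphi$ induces an isomorphism from the one-dimensional homology at $G=1$ to $\mathbb F$. Therefore

$$s_{\mathbb F}(K)=j\iff \varphi\text{ is non-zero on some cycle of bidegree }(0,j).$$

By Lemma 2.2, $\varphi$ sends a top generator of homological degree $0$ to $1$, unless its resolution has $P_2$ at the mirror switch, in which case the value is $0$.

If there is no mirror switch, then $0$ is the highest homological degree. By Lemma 3.1, it contains a resolution of level $j$. The top generator of that resolution is a cycle as required.

Now suppose that there is a mirror switch. Adjusting signs in (2), a cycle of bidegree $(0,j)$ amounts to chains

$$z_\nu\in C_0(\mathcal X_{P_\nu}),\quad y\in C_1(\mathcal X_O),\quad y'\in C_1(\mathcal X_Y),\quad h\in C_2(\mathcal X_I)$$

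with $\partial y=\partial y'=z_2-z_1$ and $\partial h=y-y'$. The value of $\varphi$ is the sum of the coefficients of $z_1$.

If this sum is non-zero, then it is non-zero on some component of $\mathcal X_Y$. The chain $z_2$ has the same sum on that component, which proves the first statement. In the second statement, the two vertices, the two paths and the homotopy provide such chains with $\varphi=1$. ∎

### 3.3. Relationship with the bridge number

Suppose that we add a disjoint circle to a switch diagram, or replace a copy of $E$ by a clasp. This changes the levels in the definition of $\mathcal X_\rho$ by a common constant, so it does not change $\mathcal X_\rho$.

**Lemma 3.4.** *Fix an even number $k$. Let $D$ be a switch diagram that is a vertical stack of $\ell$ layers, with at most $k$ strands between layers. Suppose that each layer consists of vertical strands and one cup, cap, upright switch or upright mirror switch. Then these two operations turn $D$ into a diagram of a knot with at most $k$ local maxima and $O(\ell)$ crossings.*

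*Proof.* Pad each layer on the right with caps at the bottom and cups at the top, so that it has $k$ ends on either side. The layer is now a word of bounded length in the $e_i$ and the braids $(\sigma_i\sigma_{i+1}\sigma_i)^{\pm1}$. The plat closure of the whole word is $D$ together with disjoint circles.

Replace every letter $e_i$ by the clasp $\sigma_i^2$. The result is the plat closure of a $k$-braid, so it has $k/2$ maxima and at most $k/2$ components.

Every component meets a horizontal line just below the top caps. If there are several components, two neighbouring strands on that line belong to different ones. Regard these strands as a rotated copy of $E$, and replace them by a clasp. This merges the two components and adds one maximum. Fewer than $k/2$ such steps produce a knot. ∎

## 4. Choice systems

### 4.1. Definitions and basic properties

**Definition 4.1.** A *choice system* $\mathcal S$ is a finite set of *options*, partitioned into *blocks*, together with a set of *conflicts*. A conflict is a pair of options from different blocks. A *solution* consists of one option from each block and contains no conflict. The graph $\operatorname{Sol}(\mathcal S)$ has the solutions as vertices, two being adjacent if they differ in exactly one block.

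Call a map of graphs a *contraction* if it sends adjacent vertices to adjacent or equal ones, is surjective on vertices and edges, and has connected fibres. A contraction induces a bijection on components. Gadgets of this kind are used systematically in [GKMP].

**Lemma 4.2.** *Each of the following operations $\mathcal S\rightsquigarrow\mathcal S'$ gives a contraction $\operatorname{Sol}(\mathcal S')\to\operatorname{Sol}(\mathcal S)$ that preserves the choices in all unaltered blocks.*

1. Subdivision. *Replace a conflict $uv$ by a new block $\{y,y'\}$ and conflicts $uy$ and $y'v$.*
2. Uncrossing. *Replace conflicts $y_0y_2$ and $y_1y_3$ by a new block $\{z_l: l\in\mathbb Z/4\}$, where $z_l$ conflicts with $y_l$ and $y_{l+1}$.*
3. Splitting. *Replace a block $Q_1\sqcup Q_2$ by blocks $Q_1\cup\{y_1\}$ and $Q_2\cup\{y_2\}$, and add the conflict $y_1y_2$.*

*Proof.* In the first two cases, the map forgets the new block. A set of old options is compatible with some new option exactly if it contains none of the removed conflicts. For uncrossing, this holds because a subset of $\mathbb Z/4$ contains no opposite pair exactly if it misses two consecutive elements. So the map is well defined, and its fibres are non-empty complete graphs. The union of two adjacent solutions contains no conflict, so edges lift too.

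In the third case, send a pair of choices $(p_1,p_2)$ to $p_1$ if $p_1\ne y_1$, and to $p_2$ otherwise. The fibres are again complete graphs. An edge that changes $p_1\in Q_1$ into $p_2\in Q_2$ lifts to the edge from $(p_1,p_2)$ to $(y_1,p_2)$. All other edges lift using pairs $(p_1,y_2)$ or $(y_1,p_2)$. ∎

Subdividing a conflict $zz'$ twice produces a path $z,y_1,y_2,y_3,y_4,z'$. We call this path a *wire*, with *ends* $z,z'$ and *inner blocks* $\{y_1,y_2\}$ and $\{y_3,y_4\}$.

A choice system is *wired* if it arises from another by turning every conflict into a wire, and is drawn in the plane as follows. The blocks are disjoint segments or filled triangles, with their options as vertices. The conflicts are arcs whose interiors avoid each other and the blocks.

### 4.2. Relationship with Turing machines

Let $L$ be decided by a deterministic one-tape Turing machine that uses $n$ cells on the input $x$, where $n\ge3$ is a polynomial in $|x|$. We may assume that it starts and halts on the first cell.

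**Proposition 4.3.** *There is a wired choice system $\mathcal S_x$ with two distinguished blocks $\{a_1,b_1\}$ and $\{a_2,b_2\}$ such that the following hold.*

1. *Each of $a_1,a_2$ belongs to some solution.*
2. *We have $x\in L$ if and only if a path in $\operatorname{Sol}(\mathcal S_x)$ joins a solution containing $a_1$ to a solution containing $a_2$.*
3. *The drawing is a vertical stack of $O(n)$ pieces from a finite list that depends only on the machine. Each piece is determined by a bounded window of the initial tape, with its ends marked. The options $b_1,b_2$ lie on the bottom edge.*

*Proof.* *Step 1: the machine.* We let the transition function depend on the position of the head. Add a new control state $p_1$, from which the machine sweeps to the right, overwrites the tape with the initial tape for $x$, returns, and begins its computation. Let $p_2$ be the accepting control state, which has no transitions. Delete all transitions that would leave the tape.

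Say that a configuration has *type* $\nu$ if the head is on the first cell in control state $p_\nu$. Configurations of both types exist. Every configuration has at most one successor, so each component of the undirected configuration graph contains at most one halting configuration. Hence $x\in L$ if and only if some component contains both types.

*Step 2: changing one letter at a time.* Write a configuration as a word of length $n$. A cell with tape symbol $a$ carries the letter $(a,\triangleright)$ if the head is to its right, and $(a,\triangleleft)$ if the head is to its left. It carries the *head letter* $(a,p)$ if the head is on it, in control state $p$. Divide each step of the machine into three changes:

- put a star on the head letter;
- write the new control state into the neighbouring letter to which the head moves;
- replace the starred letter by the new tape symbol and the appropriate arrow.

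Call the configurations and the intermediate words *legal*. Let $\Gamma$ be the graph of legal words, with these changes as edges. An intermediate word determines its step, so $\Gamma$ is a subdivision of the configuration graph.

A legal word consists of letters with $\triangleright$, then a middle part, then letters with $\triangleleft$. The middle part is one head letter, possibly starred, or a starred letter next to the head letter that it prescribes. Let the *$i$-th window* of a word consist of those positions $i-1,i,i+1$ that exist. The description of legal words and of the three changes shows the following.

- A word is legal if and only if it agrees in each window with some legal word.
- For two legal words that differ only in position $i$, adjacency in $\Gamma$ depends only on their $i$-th windows.

*Step 3: a choice system.* Let the block $B_i$ consist of the letters that occur in position $i$ of legal words. Consider pairs of legal words that are equal, or differ in exactly one position other than $i$, or are adjacent in $\Gamma$. For each such pair, let $F\subset B_{i-1}\cup B_i\cup B_{i+1}$ be the set of letters in their $i$-th windows. These sets $F$ are the options of a block $C_i$. Let $F$ conflict with all options in $(B_{i-1}\cup B_i\cup B_{i+1})\setminus F$.

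Finally, add the blocks $\{a_\nu,b_\nu\}$. Let $a_\nu$ conflict with all options of $B_1$ that are not of the form $(a,p_\nu)$.

By the two observations in Step 2, the choices in $B_1,\dots,B_n$ form a legal word, and adjacent solutions give equal or adjacent words. The fibre over a legal word is a non-empty product of complete graphs. An edge of $\Gamma$ lifts by choosing $b_1,b_2$ and the sets $F$ given by its two endpoints. So the solution graph contracts onto $\Gamma$.

The option $a_\nu$ can be chosen exactly over the words that begin with some $(a,p_\nu)$. Such a word is a configuration of type $\nu$ or is adjacent to one. This proves the first two statements for the present system.

*Step 4: the drawing.* Draw the blocks as disjoint polygons in a column. Put the distinguished blocks at the bottom, followed by $B_1,C_1,B_2,C_2,\dots$. The blocks have bounded size, and conflicts only join blocks at bounded distance. Both are determined by the nearby transition functions. So the conflicts can be drawn as arcs, with transverse double points, in a way that satisfies the third statement.

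Subdivide until each double point lies on two short conflicts that meet no other conflict. Remove it by uncrossing, placing $z_l$ in the corner between the arcs to $y_l$ and $y_{l+1}$. Split every polygon with more than three vertices, taking $Q_1,Q_2$ to be sets of at least two consecutive vertices, and repeat as necessary. Lastly, turn every conflict into a wire.

These modifications are local, so they preserve the third statement. They preserve the first two by Lemma 4.2. ∎

## 5. The knots $K_+$ and $K_-$

In this section, we turn $\mathcal S_x$ into a switch diagram and prove Theorem 1.2.

### 5.1. Construction

Enlarge $\mathcal S_x$ by four *control blocks*

$$U=\{u_1,u_2\},\qquad V=\{v,v'\},\qquad A_\nu=\{\alpha_\nu,\beta_\nu,\gamma_\nu\}\quad(\nu=1,2).$$

For $\nu=1,2$, add three *control wires*, joining

$$\alpha_\nu\text{ to }u_\nu,\qquad \beta_\nu\text{ to }v',\qquad \gamma_\nu\text{ to }b_\nu.$$

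Their purpose is that choosing both $u_\nu$ and $v'$ forces $\gamma_\nu$, and hence $a_\nu$.

Below the drawing of $\mathcal S_x$, draw the cycle through

$$u_1,\ \alpha_1,\ \beta_1,\ v',\ \beta_2,\ \alpha_2,\ u_2,$$

formed by four wires and three block edges. Put $v$ inside the cycle. Put $\gamma_1,\gamma_2$ outside, and join them to $b_1,b_2$ by disjoint wires. Inside the cycle, also draw a filled triangle $\tau$ with vertices $u_1,u_2,v$. Its sides $u_1v$ and $u_2v$ do not count as edges.

Take a regular neighbourhood of this whole drawing in $S^2$. The components of its complement are the *seas*. Inside the neighbourhood, surround each option by a disc, its *island*, with an arm reaching almost to the midpoint of each incident edge. The islands $u_1,u_2,v$ also have arms reaching towards the centre of $\tau$. Shade the seas and the islands, and insert tangles as follows.

- On each block edge, place one switch. Its targets are the two islands, and its pivot is an adjacent sea.
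- On each conflict, place two switches side by side. Both have the two islands as targets. Their pivots are the seas on the two sides.
- In $\tau$, place a mirror switch with pivot $v$ and targets $u_1,u_2$. Number its resolutions so that $P_\nu$ joins $v$ to $u_{3-\nu}$.

The boundaries of the shaded regions, joined by these tangles, form a switch diagram $D_x$.

The construction is local and the control part is fixed. So by Proposition 4.3, $D_x$ is a stack of $O(n)$ layers as in Lemma 3.4, with $k$ independent of $x$. Let $K_+$ be the knot given by that lemma. Its diagram has the same complexes $\mathcal X_\rho$ as $D_x$, and we compute these using $D_x$.

### 5.2. The states of top level

In a state, call an island *free* if no switch points at it. The two ends of an edge are never both free. In particular, each block has at most one free island. Call a state *good* if every block other than $U$ has a free island.

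We note three facts.

- In a good state, the two ends of a wire are not both free. Indeed, if $z$ is free, then so are $y_2$ and $y_4$.
- Every solution is the set of free islands of some state: point all switches away from its options.
- A flip between good states changes the free island of at most one block other than $U$, since only one island can stop being free.

**Lemma 5.1.** *The vertices of $\mathcal X_\rho$ are the good states that satisfy the following additional condition.*

| $\rho$ | condition |
|---|---|
| $I$ | none |
| $O$ | $u_1$ or $u_2$ is free |
| $Y$ | $v'$ is free |
| $P_\nu$ | $u_\nu$ and $v'$ are free |

*All five complexes are non-empty.*

*Proof.* The circles of a resolution bound a shaded surface $\Sigma\subset S^2$. If $\Sigma$ has $c(\Sigma)$ components, then

$$\text{number of circles}=2c(\Sigma)-\chi(\Sigma).\tag{3}$$

Compared with $O$, each of $P_1,P_2,I$ lowers $\chi(\Sigma)$ by $1$, and $Y$ lowers it by $2$. Taking the shifts of Lemma 2.1 into account, the level of a state is

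$$\text{const}+2c(\Sigma)+\begin{cases}0&\text{if }\rho\in\{P_1,P_2,O\},\\2&\text{if }\rho\in\{Y,I\},\end{cases}\tag{4}$$

where the constant depends on neither the state nor $\rho$.

Call a wire *broken* if none of its four inner islands is free, and let $w$ be the number of broken wires. If an inner island is free, then both switches on its conflict point at the other end of that conflict. This joins the seas on the two sides of the wire.

The union of $\tau$ and the non-inner blocks has connected complement. So one can pass from any sea to any other by crossing only wires. It follows that at most $1+w$ components of $\Sigma$ contain a sea.

Let $b$ be the number of blocks other than $U$ and $V$. These blocks contain at most $b-2w$ free islands, and their other islands are attached to seas. Let $\kappa$ be the number of components of $\Sigma$ that contain an island of $U\cup V$ but no sea. Then

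$$c(\Sigma)\le(1+w)+(b-2w)+\kappa\le b+1+\kappa.$$

Equality throughout holds exactly if each of the $b$ blocks has a free island.

It remains to maximise $\kappa$.

- For $\rho=O$, we have $\kappa\le2$, with equality exactly if $U$ and $V$ both have free islands.
- For $\rho=P_\nu$, the candidates are $u_\nu$, $v'$ and $v\cup u_{3-\nu}$. The last of these excludes the other two. So $\kappa\le2$, with equality exactly if $u_\nu$ and $v'$ are free.
- For $\rho=I$, the switch on $u_1u_2$ attaches $u_1\cup u_2$ to a sea. So $\kappa\le1$, with equality exactly if $V$ has a free island.
- For $\rho=Y$, the same switch also attaches $v$. So $\kappa\le1$, with equality exactly if $v'$ is free.

By (4), the resulting upper bound for the level is the same for all $\rho$. It is attained exactly by the states listed in the table.

Such states exist. Take a solution of $\mathcal S_x$ containing $a_\nu$, and add $u_\nu,v',\gamma_\nu,\alpha_{3-\nu}$. No control wire has both ends chosen, so this extends to a solution of the enlarged system. It gives a vertex of $\mathcal X_{P_\nu}$, which also lies in $\mathcal X_O$, $\mathcal X_Y$ and $\mathcal X_I$. ∎

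**Lemma 5.2.** *Suppose that varying two switches of a state gives four good states. Then these four states are the vertices of a square in $\mathcal X_I$.*

*Proof.* Let $W$ be the set of islands outside $U$ that are free in at least one of the four states. Call one of the two switches *sliding* if it has a target in $W$. Let $r$ be the number of sliding switches.

Flip a sliding switch in a state in which that target is free. The new state is good, so the other target becomes free and lies in the same block. Two sliding switches cannot belong to the same block, for then one of the four states would orient a triangle cyclically and leave it without a free island. Hence $|W|\ge b+1+r$, with $b$ as above.

Resolve the sliding switches as $O$, the other $2-r$ varying switches as $Y$, and the mirror switch as $I$. Every island in $W$ is then a component of the shaded surface, and there is at least one more component containing a sea. At the four vertices, we had $c(\Sigma)=b+2$. So $c(\Sigma)$ has grown by at least $r$, while $\chi(\Sigma)$ has grown by $r-(2-r)$.

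By (3), there are at least two more circles than at the vertices. The quantum shift has dropped by $2$, so this square has level $j$. ∎

### 5.3. Two homotopic paths

**Proposition 5.3.** *If $x\in L$, then the complexes $\mathcal X_\rho$ satisfy the hypothesis of Proposition 3.3(2).*

We will find both paths in a contractible cube complex of good states. For a set $Z$ of states, let $\mathcal Q(Z)$ be the union of those faces of the cube $[0,1]^N$ whose vertices all lie in $Z$.

Suppose that $x\in L$. Consider settings of the switches of $\mathcal S_x$ alone, in which each block of $\mathcal S_x$ has a free island. The settings that give a fixed solution form a cube. An edge of $\operatorname{Sol}(\mathcal S_x)$ is realised by flipping one block switch, with all other switches pointing away from both solutions.

By Proposition 4.3, there is therefore a sequence $\mu_0,\dots,\mu_\ell$ of such settings, related by flips, with $a_1$ free in $\mu_0$ and $a_2$ free in $\mu_\ell$. Choose a shortest such sequence. Its terms are distinct, and only consecutive terms differ by a single flip.

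An ordering of $A_\nu$ prescribes a setting of its three switches: each points at the later of its two targets. Let $Z$ be the set of good states in which

- the switches of $\mathcal S_x$ are set as in one of $\mu_0,\dots,\mu_\ell$, and
- each $A_\nu$ is ordered as $\gamma\alpha\beta$, $\alpha\gamma\beta$, $\alpha\beta\gamma$ or $\beta\alpha\gamma$.

In each case, the first island of the ordering is the free one.

To *retract* a wire $z,y_1,y_2,y_3,y_4,z'$ to its end $z$ means to set its switches one at a time, in the following order:

- those on $zy_1$ to point at $z$;
- those on $y_1y_2$, and then those on $y_2y_3$, to point at $y_2$;
- those on $y_3y_4$, and then those on $y_4z'$, to point at $y_4$.

If $z$ is not free, or if $z\in U$, then a good state stays good at every step. Afterwards, no switch of the wire points at $z'$.

**Lemma 5.4.** *The complex $\mathcal Q(Z)$ is contractible.*

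*Proof.* Suppose that a set of states $Z'$ is closed under putting one particular switch into one particular position. Moving that coordinate linearly is then a deformation retraction of $\mathcal Q(Z')$ onto $\mathcal Q(Z'')$, where $Z''\subset Z'$ consists of the states in which the switch has that position. We apply this observation to the following settings in turn.

1. Retract the wire between $u_\nu$ and $\alpha_\nu$ to $u_\nu$, for $\nu=1,2$.
2. In each $A_\nu$, point the switch on $\alpha\gamma$ at $\gamma$, then that on $\alpha\beta$ at $\beta$, then that on $\beta\gamma$ at $\gamma$. These settings preserve our four orderings. Whenever they change an ordering, the new one begins with $\alpha_\nu$, which is free by the first step.
3. Retract the remaining control wires to $\beta_\nu$ and $\gamma_\nu$, which are now not free.
4. Point the switch on $vv'$ at $v$. The island $v'$ is then free by the third step.

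Each setting maps the remaining set of states into itself. At the end, all control switches are fixed, and none points at $b_1$ or $b_2$. Exactly one state remains for each $\mu_i$. These states span an interval, or a point if $\ell=0$. ∎

*Proof of Proposition 5.3.* We describe two kinds of moves, each a sequence of flips within $Z$.

The move $y\to y'$ changes the free island of a control block from $y$ to $y'$. In $A_\nu$, we require one of the two to be $\alpha_\nu$. The move is available if no wire at $y'$ has its far end free. To perform it, retract these wires to their far ends and flip the switch on $yy'$. In $A_\nu$, it may be necessary to flip the switch on $\beta_\nu\gamma_\nu$ first. The other control blocks keep their free islands.

The move *run* is available if neither $\gamma_1$ nor $\gamma_2$ is free. It retracts their wires to them, and then passes from $\mu_0$ to $\mu_\ell$.

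Choose a state in $Z$ with setting $\mu_0$ and free islands $u_1,v',\gamma_1,\alpha_2$. This is possible because $b_1$ is not free in $\mu_0$. The state is a vertex of $\mathcal X_{P_1}$, and both paths start there. They will use that $b_2$ is not free in $\mu_\ell$.

*The path in $\mathcal X_Y$.* Retract the wire at $u_1$ to $u_1$. Perform $\gamma_1\to\alpha_1$, then run, then $\alpha_2\to\gamma_2$. Retract the wire at $u_2$ to $\alpha_2$, and point the switch on $u_1u_2$ at $u_1$. The island $v'$ is free throughout.

*The path in $\mathcal X_O$.* Perform the moves

$$v'\to v,\quad \alpha_2\to\beta_2,\quad u_1\to u_2,\quad \gamma_1\to\alpha_1,\quad\text{run},$$

followed by

$$\alpha_1\to\beta_1,\quad u_2\to u_1,\quad \beta_2\to\alpha_2,\quad \alpha_2\to\gamma_2,\quad u_1\to u_2,\quad \beta_1\to\alpha_1,\quad v\to v'.$$

Each move is available when it is made, and $U$ has a free island throughout.

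Both sequences end with setting $\mu_\ell$ and free islands $u_2,v',\alpha_1,\gamma_2$. Extend both by retracting each control wire to a fixed non-free end, and by ordering $A_1$ as $\alpha\beta\gamma$. They now end at the same vertex of $\mathcal X_{P_2}$. By Lemmas 5.1 and 3.2, they define paths in $\mathcal X_Y$ and $\mathcal X_O$.

By Lemma 5.4, the two sequences are related by inserting and deleting backtracks and by moving across squares of $\mathcal Q(Z)$. By Lemmas 3.2 and 5.2, each of these operations preserves the homotopy class of the path in $\mathcal X_I$. ∎

### 5.4. The crossing change

*Proof of Theorem 1.2.* Let $j$ be the top level of the diagram of $K_+$, and put $m=j-2$. The diagram can be written down in polynomial time. So can $j$, using (3), the count in Lemma 5.1, and the numbers of circles and clasps added in Lemma 3.4.

If $x\in L$, then $s_{\mathbb F}(K_+)=j$ by Propositions 5.3 and 3.3.

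Conversely, suppose that $s_{\mathbb F}(K_+)=j$. By Proposition 3.3, a sequence of flips through good states joins a vertex of $\mathcal X_{P_1}$ to a vertex of $\mathcal X_{P_2}$. At a vertex of $\mathcal X_{P_\nu}$, the islands $u_\nu$ and $v'$ are free, so $\alpha_\nu$ and $\beta_\nu$ are not. Hence $\gamma_\nu$ is free, $b_\nu$ is not, and $a_\nu$ is free. The free islands in $\mathcal S_x$ therefore trace a path from a solution containing $a_1$ to a solution containing $a_2$. By Proposition 4.3, $x\in L$.

We now define $K_-$. A switch or mirror switch is isotopic to three diameters of the disc at three different heights. The resolution $I$ contains the middle diameter, and each $P_\nu$ contains one of the other two. Rotating the disc permutes the diameters cyclically. So three of the six orders of heights give switches, and the other three give mirror switches.

Exchange the two upper heights in the mirror switch of $K_+$, and call the resulting knot $K_-$. This changes one crossing from positive to negative. It turns the mirror switch into a switch, whose summands of homological degree $0$ are the old $I$ and one of the old $P_\nu$.

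By Lemma 2.1, the quantum shifts of these two summands have dropped by $4$ and by $2$, respectively. The top level of the new diagram is attained in homological degree $0$, and $\mathcal X_{P_\nu}$ is non-empty. So this top level is $j-2$. Proposition 3.3 gives $s_{\mathbb F}(K_-)=m$.

Finally, the second map in (1) has quantum degree $0$ and induces an isomorphism at $G=1$. Hence $s_{\mathbb F}(K_+)\ge m$. If $x\notin L$, then $s_{\mathbb F}(K_+)<m+2$, and parity gives $s_{\mathbb F}(K_+)=m$. ∎

## 6. Applications to computational complexity

Throughout this section, put $J_x=K_+\mathbin\#-K_-$, where $-K_-$ is the reversed mirror image of $K_-$. Stacking the two diagrams gives a diagram of $J_x$ with $O(n)$ crossings and at most $2k$ local maxima. By Theorem 1.2,

$$s_{\mathbb F}(J_x)=2\ \text{ if }x\in L,\qquad s_{\mathbb F}(J_x)=0\ \text{ if }x\notin L.\tag{5}$$

*Proof of Theorem 1.1.* Hardness follows from (5) for a PSPACE-complete language $L$, since PSPACE is closed under complements.

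For membership, we may assume that $\mathbb F$ is a prime field. Consider the reduced cube complex of a diagram with $c$ crossings, at $G=1$. It has a basis of size $2^{O(c)}$. The matrix entries of its differentials $d^i$ lie in $\{0,\pm1\}$, and each can be computed in polynomial time.

Let $F_a$ be spanned by the basis elements of homological degree $0$ and quantum degree at least $a$. Let $\pi_a$ be the projection onto the span of the other basis elements. Then $s_{\mathbb F}\ge a$ if and only if $F_a$ contains a cycle that is not a boundary. Equivalently,

$$\dim F_a-\operatorname{rank}(d^0|_{F_a})>\operatorname{rank}d^{-1}-\operatorname{rank}(\pi_a\circ d^{-1}).$$

Over $\mathbb Q$ or a fixed finite field, the rank of such a matrix of size $M$ is computable by uniform circuits of polynomial size and polylogarithmic depth [Mul, BCP]. It is therefore computable in space $(\log M)^{O(1)}$. We apply this with $M=2^{O(c)}$, recomputing entries when they are needed. This determines $s_{\mathbb F}$ in polynomial space. ∎

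*Proof of Corollary 1.3.* (1) Let $L$ be PSPACE-complete, and let $J_x$ have $c_0$ crossings. Fix an integer $p>1/\varepsilon$, and stack $c_0^p$ copies of $J_x$ to form their connected sum. This diagram has bounded girth and $c=c_0^{p+1}$ crossings. Its invariant is $0$ or $2c_0^p$. Since $c^{1-\varepsilon}<c_0^p$, an approximation distinguishes the two cases.

(2) By the space hierarchy theorem [Sip, Theorem 9.3], some language $L$ is decidable in space $O(|x|)$ but not in space $o(|x|)$. For this language, $J_x$ has $O(|x|)$ crossings.

The diagram of $J_x$ can be produced in logarithmic space. Indeed, its pieces are read off from bounded windows of the initial tape, and the last step of Lemma 3.4 only requires tracking a permutation of $k$ strands. An algorithm for $s_{\mathbb F}$ with work space $o(c)$ would thus decide $L$ in space $o(|x|)$, by (5).

(3) Let $\mathfrak u(K;\mathbb F)$ be the largest order of $G$-torsion in the homology of $\operatorname{CBN}(K)$ over $\mathbb F[G]$. By [LMZ, Theorem 1.1 and Section 3.5], it is at most the unknotting number, and

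$$\lambda^0(K;\mathbb F)=\max\{|s_{\mathbb F}(K)|/2,\ \mathfrak u(K;\mathbb F)\}.$$

With $L$ and $c_0$ as in the first part, put $K=J_x\mathbin\#T(2,2c_0+1)$. Both summands have unknotting number at most $c_0$. The complex of a connected sum is the tensor product of the complexes of its summands, so the Künneth formula gives $\mathfrak u(K;\mathbb F)\le c_0$. Therefore $\lambda^0(K;\mathbb F)=c_0+s_{\mathbb F}(J_x)/2$, which decides whether $x\in L$. ∎

**Remark 6.1.** One crossing change turns $J_x$ into the ribbon knot $K_-\mathbin\#-K_-$. So the hardness in Theorem 1.1 persists for knots of smooth slice genus at most one. Our construction bounds the bridge number but not the braid index, and we have not tried to find the smallest possible $k$.

## Appendix A. The Bar-Natan complexes of clasps and switches

*Proof of Lemma 2.1.* We use delooping and Gaussian elimination [BN2]. Before normalisation, the cube of resolutions of $\sigma_1\sigma_2\sigma_1$ has the following vertices.

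| $000$ | $100,\ 001$ | $010$ | $110$ | $011$ | $101$ | $111$ |
|---|---|---|---|---|---|---|
| $I$ | $qY$ | $qO$ | $q^2e_1e_2$ | $q^2e_2e_1$ | $q^2(Y\sqcup\bigcirc)$ | $q^3Y$ |

Deloop the vertex $101$ into $q^3Y\oplus qY$. The component from its first summand to $111$ is $\pm\mathrm{id}$. So are the components from $100$ and $001$ to its second summand. Cancel the first summand against $111$, and the second against $001$. The only new component runs from $100$ to $011$, and is a saddle up to sign.

We are left with

$$I\longrightarrow q(O\oplus Y)\longrightarrow q^2(P_1\oplus P_2),$$

in which all six components are saddles up to sign. Change the signs of the summands so that the first map has signs $(+,-)$ and the map out of $O$ has signs $(-,+)$. The two composites of saddles from $I$ to $P_\nu$ are the same disc. So $d^2=0$ forces the map out of $Y$ to have signs $(-,+)$ as well.

With the alternating orientation, the switch has one positive and two negative crossings. The normalising shift is therefore $t^{-2}q^{-3}$. Mirroring dualises the complex.

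For $\sigma_1^2$, deloop the vertex $11$ into $q^3E\oplus qE$, and cancel the second summand against $01$. This leaves $1\to qE\to q^3E$, where the first map is a saddle and the second is $\pm(X_1-X_2)$. Both crossings are negative, so the normalising shift is $t^{-2}q^{-4}$. ∎
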